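\documentclass[10pt]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{numreq}{Numerical Requirement}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bk}{\mathbb K}
\newcommand{\bt}{\mathbb T}
\newcommand{\mcd}{\mathcal D}
\newcommand{\mct}{\mathcal T}
\newcommand{\mcw}{\mathcal W}
\newcommand{\tst}{\mathbf t}
\newcommand{\trees}{\mathcal T\!\!rees}
\newcommand{\diff}{\mathrm{Diff}^\infty(\mathbb T)}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\par\noindent$\vdash$\ \ \ }
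\newcommand{\qed}{\nopagebreak\hfill$\dashv$\par\bigskip}

\title{Araki--Woods Factors are Unclassifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1968 Araki and Woods set out to classify von Neumann's infinite tensor products of matrix algebras in terms of their eigenvalue lists. We show that this program cannot be completed by Borel methods: the isomorphism relation is a complete analytic set. The same holds for orbit equivalence of product odometers, and for orbit equivalence, with respect to Lebesgue measure, of $C^\infty$ diffeomorphisms of the circle.
\end{abstract}

\tableofcontents

\section{Introduction}

Infinite tensor products were introduced by von Neumann \cite{vN}. Given a sequence $\lambda=\la\lambda_n:n\ge1\ra$ of strictly positive probability vectors of finite lengths $r_n\ge 2$, one forms the factor
\[
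M(\lambda)=\bigotimes_{n\ge 1}\big(M_{r_n}(\mathbb C),\ \mathrm{Tr}(\mathrm{diag}(\lambda_n)\,\cdot\,)\big).
\]
These are the \emph{Araki--Woods}, or \emph{ITPFI}, factors. We call $\lambda$ a \emph{weight sequence}. The isomorphism problem asks for a way to decide, from $\lambda$ and $\lambda'$, whether $M(\lambda)\cong M(\lambda')$.

The problem began with notable successes. Powers \cite{Powers} distinguished a continuum of these factors. Araki and Woods \cite{AW} introduced the asymptotic ratio set and, in later terminology, classified all of them except those of type $\mathrm{III}_0$. Krieger \cite{Krieger} showed that the remaining case is equivalent to the conjugacy problem for an associated ergodic flow. Connes and Woods \cite{CW1,CW2} identified the flows that occur. They are the \emph{approximately transitive} flows, or equivalently the tail boundaries of random walks on $\R$ with time dependent steps.

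There are also negative results. Woods \cite{Woods} proved that real numbers cannot be assigned as complete invariants in a Borel way. Sasyk and T\"ornquist \cite{ST} proved the same for countable structures. Such theorems exclude particular kinds of invariants. They leave room for others, such as measure classes or spectral data, and for a criterion in terms of limits and convergent series formed from $\lambda$ and $\lambda'$. Any criterion of that kind, even one of countable transfinite length, defines a Borel set of pairs. So a basic question remained:

\begin{center}
Is isomorphism of Araki--Woods factors a Borel relation?
\end{center}

We know of no earlier answer. For general ergodic transformations the corresponding relation is not Borel, by the theorem of Foreman, Rudolph and Weiss \cite{FRW}, and Krieger's theorem transfers this to the class of all injective factors. That argument does not reach infinite tensor products, because approximate transitivity is a severe restriction on a flow. It is a relative of the rank one property, and on rank one transformations isomorphism \emph{is} Borel \cite[Theorem 51]{FRW}.

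Foreman and Weiss \cite{FW} showed how to move the theorem of \cite{FRW} into a restricted class, in their case the diffeomorphisms of the torus. They work with a combinatorial presentation of the class in which each system has a canonical timing factor. They measure how far an isomorphism displaces this factor, and so reduce arbitrary isomorphisms to ones that respect the timing. Other restricted classes and relations have since been treated, for example in \cite{GK,Kunde,DGKKK}. We carry out the plan of \cite{FW} for tail boundaries of random walks, and obtain:

\begin{theorem}\label{main}
The set of pairs $(\lambda,\lambda')$ of weight sequences with $M(\lambda)\cong M(\lambda')$ is not Borel.
\end{theorem}

The proof is by a reduction from the space of trees, and it applies equally to two problems in dynamics. Write $O(\lambda)$ for the adding machine on $\prod_n\{1,\dots,r_n\}$ with the measure $\bigotimes_n\lambda_n$. Two nonsingular transformations are \emph{orbit equivalent} if some nonsingular isomorphism of their measure spaces takes almost every orbit onto an orbit. Diffeomorphisms of the circle $\bt=\R/\Z$ are always considered with Lebesgue measure. The precise result is:

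\begin{theorem}\label{precise}
There are an irrational $\alpha$ and continuous maps assigning to each tree $\mct$ weight sequences $\lambda^0,\lambda^1$ and diffeomorphisms $f^0,f^1\in\diff$ with rotation number $\alpha$, such that $M(\lambda^0)$ and $M(\lambda^1)$ have type $\mathrm{III}_0$ and the following are equivalent:
\begin{enumerate}
\item $\mct$ has an infinite branch;
\item $M(\lambda^0)\cong M(\lambda^1)$;
\item $O(\lambda^0)$ and $O(\lambda^1)$ are orbit equivalent;
\item $f^0$ and $f^1$ are orbit equivalent.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Each of the following is a complete analytic set of pairs, and so is not Borel:
\begin{itemize}
\item isomorphism of Araki--Woods factors;
\item orbit equivalence of non-atomic product odometers;
\item orbit equivalence of $C^\infty$ diffeomorphisms of the circle.
\end{itemize}
In particular none of them has Borel computable complete invariants whose own equivalence is a Borel relation.
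\end{corollary}

All of the diffeomorphisms in Theorem \ref{precise} are topologically conjugate to the same rotation. So the complexity occurs inside a single class of the Poincar\'e--Denjoy classification.

Two questions are not settled by our construction.
\begin{description}
\item[Problem 1] Is isomorphism Borel on the weight sequences with $r_n=2$ for all $n$? The theorem of \cite{ST} already holds for these, whereas our matrix sizes are unbounded.
\item[Problem 2] Is isomorphism of countable graphs Borel reducible, as an equivalence relation, to isomorphism of Araki--Woods factors?
\end{description}

Several ingredients are borrowed. Coding a branch as a coherent sequence of odd elements in sums of copies of $\Z/2\Z$ comes from \cite{FRW}, and is related to Solecki's group trees \cite{Solecki}. The notions of displacement, central value and synchronous isomorphism are adapted from \cite{FW}. The random walk description of the flows is from \cite{CW2}. Our systems have symmetries that are not produced by translating the timing factor. A precedent is the example of Downarowicz and Kwiatkowski \cite{DK}, a rank one $\Z^2$-action whose centralizer is larger than its weak closure. Katznelson \cite{Katz} proved that product odometers are orbit equivalent to smooth circle diffeomorphisms. Section \ref{smooth} proves the version with continuous dependence that we need, by the method of Anosov and Katok \cite{AK}. What is new is the class of random walks in Section \ref{relay} and the determination of their isomorphisms.

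\section{An Outline of the Argument}

We build random walks on $\Z$ whose steps are independent and have a sum that converges in the 2-adic integers $\Z_2$. This sum maps the tail boundary to an odometer, which is the timing factor.

The 2-adic digits are grouped into blocks, and block $n$ is written on by steps $n$ and $n+1$. Step $n$ carries a vector $y_n$ of bits. The digits reveal $y_n$ only to someone who knows $y_{n+1}$. So there is hidden information that is handed from each step to the next, although the steps are independent. We call the boundaries \emph{relay systems}.

At each handover the vector is altered, or not, according to a fair coin. The alteration encodes a linear equation over the field with two elements, which we call a \emph{test}. The argument has four parts.
\begin{enumerate}
\item An isomorphism of relay systems acts on the timing factor as a translation. Each block has two rows of digits, and only one row, chosen at random, has room to be translated. This forces the translation to be an integer (Theorem \ref{central}). So we may assume that the isomorphism is synchronous.
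\item A synchronous isomorphism adds a constant sequence $a$ to half of the hidden bits. It can be defined on the other half exactly when, in each of countably many families of tests, $a$ fails only finitely many (Theorem \ref{criterion}).
\item Every relay system is realized, continuously in its tests, by a weight sequence and by a circle diffeomorphism (Propositions \ref{weights} and \ref{realization}).
\item A tree determines tests for which such an $a$ exists exactly when the tree has an infinite branch (Section \ref{proof}).
\end{enumerate}

\section{Preliminaries}

Measure spaces are standard, null sets are ignored, and isomorphisms are only required to be nonsingular. Two points of a product space are \emph{tail equivalent} if they agree in all but finitely many coordinates.

\subsection{Associated Flows}

Let $\mathcal R$ be an ergodic nonsingular equivalence relation with countable classes on $X$. Let $\kappa:\mathcal R\to G$ be a cocycle, where $G$ is $\Z$ or $\R$. Define a relation on $X\times G$ by
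\[
(x,g)\sim(x',g-\kappa(x,x'))\qquad\text{for }(x,x')\in\mathcal R.
\]
Translation in the second coordinate induces an action of $G$ on the space of ergodic components of $\sim$, the \emph{Mackey action} of $\kappa$. It is unchanged when $\mathcal R$ is restricted to a set of positive measure (see \cite{Schmidt}).

The \emph{associated flow} of an ergodic transformation is the Mackey action of minus the logarithm of the Radon--Nikodym cocycle of its orbit relation.\footnote{Some authors use the opposite sign. This reverses all of the flows and does not affect which ones are conjugate.} If $\bigotimes\lambda_n$ is non-atomic, then the orbits of $O(\lambda)$ are the tail classes, this cocycle is $\sum_n\log(\lambda_n(x_n)/\lambda_n(x_n'))$, and the crossed product of $O(\lambda)$ is $M(\lambda)$ (see \cite{CW1}).

\begin{theorem}[Krieger \cite{Krieger}]\label{krieger}
Let $T$ and $T'$ be ergodic nonsingular transformations whose associated flows have no orbit of positive measure, that is, transformations of type $\mathrm{III}_0$. Then the following are equivalent: $T$ and $T'$ are orbit equivalent; their crossed products are isomorphic; their associated flows are conjugate.
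\end{theorem}

The next two lemmas are well known. They let us work with $\Z$-actions.

\begin{lemma}\label{suspension}
Two ergodic transformations are isomorphic if and only if their suspension flows under the constant roof $\log 2$ are conjugate.
\end{lemma}

\pf Let $\Psi$ conjugate the suspensions, and let $h,h'$ be the height functions, taken modulo $\log 2$. Then $h'\circ\Psi-h$ is flow invariant, hence constant. Composing $\Psi$ with an element of the flow, we may assume that it preserves height. The time $\log 2$ map acts on each level as the base transformation, so the restriction of $\Psi$ to almost any level is an isomorphism of the bases. The other direction is clear.\qed

\begin{lemma}\label{splitting}
Let $\Omega_n$ be finite sets of size at least $2$ with uniform measure. Let $Y_n:\Omega_n\to\{0,1,2,\dots\}$, and let $K_n\ge1$ be integers. Form $\lambda_n$ by splitting each $\omega\in\Omega_n$ into $K_n2^{Y_n(\omega)}$ points of equal mass. Then the associated flow of $O(\lambda)$ is the suspension, under the roof $\log2$, of the Mackey action of the $\Z$-valued cocycle
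\begin{equation}\label{cocycle}
\kappa(\omega,\omega')=\sum_n\big(Y_n(\omega_n')-Y_n(\omega_n)\big)
\end{equation}
on the tail relation of $\Omega=\prod_n\Omega_n$.
\end{lemma}

\pf A point of the odometer consists of some $\omega\in\Omega$ and a sequence of indices naming the pieces. The cocycle defining the associated flow is $\kappa\log2$. A $\sim$-invariant function is therefore unaffected by changing finitely many indices. Given $\omega$ the indices are independent, so by the zero-one law the function depends only on $\omega$ and the real coordinate. Hence the flow is the Mackey action of $\kappa\log 2$ on $\Omega$. Writing $\R$ as $\Z\log2+[0,\log 2)$ exhibits it as the stated suspension.\qed

\subsection{Descriptive Set Theory Basics}\label{dst}

Let $\sigma_1=\emptyset,\sigma_2,\sigma_3,\dots$ enumerate the finite sequences of natural numbers. A \emph{tree} is a set of such sequences closed under initial segments. The trees form a compact space $\trees$ in the product topology. The set of trees with an infinite branch is \emph{complete analytic}: it is analytic, and every analytic subset of a zero-dimensional Polish space is its preimage under a continuous map. Complete analytic sets are not Borel. See \cite{Kechris}.

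The weight sequences form a Polish space $\mcw$, the countable power of a disjoint union of open simplices. The three relations in Corollary \ref{cor} are analytic for standard reasons. The GNS construction is a Borel map from $\mcw$ to the Effros space of von Neumann algebras, where isomorphism is analytic (see \cite{Effros,ST}). Non-atomic odometers and circle diffeomorphisms can be placed, in a Borel way, in the Polish group of nonsingular transformations of $[0,1)$. Orbit equivalence then asserts the existence of an element of this group satisfying a Borel condition.

\section{Relay Systems}\label{relay}

\subsection{Tests}

Let $\F=\{0,1\}$ be the field with two elements. For $n\ge 0$ let $V_n=\F^n\times\F^n$, and index its $2n$ coordinates by a set $J_n$. If $y=(w,z)\in V_m$ and $n\le m$, then $y\rest n=(w\rest n,z\rest n)\in V_n$ is obtained by keeping the first $n$ coordinates of each half. We write $\mathbf 1_s$ for the $s^{th}$ standard basis vector. For $\xi\in\F^n$ and a sequence $a$ of at least $n$ bits, put $\xi\cdot a=\sum_{i\le n}\xi(i)a(i)$.

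\begin{definition}
A \emph{test sequence} is a sequence $\tst=\la(\xi_n,s_n,\varepsilon_n):n\ge1\ra$ with $\xi_n\in\F^n$, $s_n\in\{1,\dots,n\}$ and $\varepsilon_n\in\F$. Two test sequences are \emph{parallel} if they have the same $\xi_n$ and $s_n$ for every $n$.
\end{definition}

The test sequences form a product of finite sets, and we give it the product topology. Given $\tst$ and $c\in\F$, define an involution of $V_n$ by
\begin{equation}\label{g}
g_{n,c}(w,z)=\big(w,\ z+c\,(\xi_n\cdot w+\varepsilon_n)\,\mathbf 1_{s_n}\big).
\end{equation}

\subsection{Blocks of Digits}

Put $N_n=8^n$ and $B_n=8N_n$. For $n\ge1$, \emph{block $n$} is the array of \emph{cells} $(n,c,j)$ with $c\in\{0,1\}$ and $j\in J_n$. It has two rows and $2n$ columns. Each cell $\iota$ of block $n$ has \emph{base} $B_\iota=B_n$. List all of the cells, one block after another. The \emph{place value} $m_\iota$ of a cell is the product of the bases of the cells listed before it. An assignment of integers $\beta_\iota$ to the cells is an \emph{expansion} of the number $\sum_\iota\beta_\iota m_\iota\in\Z_2$.

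\begin{lemma}\label{digits}
\begin{enumerate}
\item Two expansions $(\beta_\iota)$ and $(\beta'_\iota)$ of the same number with $|\beta_\iota-\beta'_\iota|<B_\iota$ for all $\iota$ are equal.
\item Every integer has a finitely supported expansion with $|\beta_\iota|\le B_\iota/2$.
\end{enumerate}
\end{lemma}

\pf For the first item, reduce modulo $m_\iota B_\iota$, where $\iota$ is the first cell at which the expansions differ. For the second, repeatedly divide with remainder of least absolute value.\qed

Let $\mathcal A_n=\{3,\dots,2N_n+1\}^{J_n}$. Let $\mcd_n$ be the set of ways of filling block $n$ so that one row, the \emph{active} row, belongs to $\mathcal A_n$ and the other belongs to $\{0,1\}^{J_n}$. The \emph{checksum} of such a block is the sum of its two rows modulo $2$, an element of $V_n$. An element of $\mcd_n$ is determined by the index $c\in\{0,1\}$ of the active row, the contents $A\in\mathcal A_n$ of that row, and the checksum $\chi\in V_n$. All triples $(c,A,\chi)$ occur.

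Let $\mcd=\prod_n\mcd_n$, and let $\nu$ be the product of the uniform measures. By Lemma \ref{digits} we can view $\mcd$ as a subset of $\Z_2$. Two points of $\mcd$ differ in each cell by at most $2N_n+1<B_n/2$. So the lemma also gives:
\begin{equation}\label{integer}
\text{for } d,d'\in\mcd,\quad d'-d\in\Z\iff d\text{ and }d'\text{ differ in finitely many blocks.}
\end{equation}

\subsection{The Steps of the Walk}

Fix a test sequence $\tst$. For $n\ge1$ let
\[
E_n=\{2,\dots,2N_n+1\}^{J_n},\qquad \Omega_n=\{0,1\}\times E_n\times V_{n-1}.
\]
Give $\Omega_n$ the uniform measure and $\Omega=\prod_n\Omega_n$ the product measure. For $\omega_n=(c_n,e_n,u_n)\in\Omega_n$, let $\bar e_n\in V_n$ be $e_n$ modulo $2$ and define
\[
y_n=g_{n,c_n}(\bar e_n)\in V_n,\qquad u_n^c=u_n+c\,\big(y_n\rest(n-1)\big)\in V_{n-1}\quad(c=0,1).
\]
Step $n$ writes $e_n$ in row $c_n$ of block $n$, and it writes $u_n^0$ and $u_n^1$ in the two rows of block $n-1$. Explicitly, reading bits as the integers $0$ and $1$,
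\begin{equation}\label{step}
Y_n(\omega_n)=\sum_{j\in J_n}e_n(j)\,m_{(n,c_n,j)}+\sum_{c=0,1}\ \sum_{j\in J_{n-1}}u_n^c(j)\,m_{(n-1,c,j)}.
\end{equation}
For $n=1$ the second sum is empty.

\begin{definition}
The weight sequence $\lambda(\tst)$ is obtained from the functions \eqref{step} as in Lemma \ref{splitting}, with $K_n=1$.
\end{definition}

The vector $\lambda_n(\tst)$ depends only on the $n^{th}$ test. Hence $\tst\mapsto\lambda(\tst)$ is continuous.

\subsection{An Explicit Description of the Boundary}

The series $\sum_nY_n(\omega_n)$ converges in $\Z_2$. Block $n$ receives contributions only from steps $n$ and $n+1$. Put $u_n'=u_{n+1}^{c_n}$. Then row $c_n$ of block $n$ contains the integer vector $A_n=e_n+u_n'$, and the other row contains $u_{n+1}^{1-c_n}$. Since $u_{n+1}^0+u_{n+1}^1=y_{n+1}\rest n$ and $\bar e_n=g_{n,c_n}(y_n)$, the sum of the two rows modulo $2$ is
\begin{equation}\label{checksum}
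\chi_n=g_{n,c_n}(y_n)+y_{n+1}\rest n .
\end{equation}
Call $\omega$ \emph{regular} if $A_n\in\mathcal A_n$ for every $n$. Let
\[
S=\prod_{n\ge1}\big(\{0,1\}\times\mathcal A_n\times V_n\big),
\]
and let $\mu$ be the product of the uniform measures. The space $(S,\mu)$ does not depend on $\tst$.

\begin{lemma}\label{model}
The set of regular points has positive measure. The map $\omega\mapsto\la(c_n,A_n,y_n):n\ge1\ra$ is a measure preserving bijection from this set, with normalized measure, onto $(S,\mu)$. It carries tail equivalence onto tail equivalence.
\end{lemma}

\pf We have $u_n'=u_{n+1}+c_n(y_{n+1}\rest n)$, where $y_{n+1}$ is a function of $(c_{n+1},e_{n+1})$, and $u_1$ takes only one value. Therefore $\omega\mapsto\la(c_n,e_n,u_n')\ra$ is a measure preserving bijection from $\Omega$ onto $\prod_n(\{0,1\}\times E_n\times V_n)$. Both it and its inverse preserve tail equivalence.

In these coordinates regularity is a separate condition on each triple. It fails in column $j$ exactly when $(e_n(j),u_n'(j))$ is $(2,0)$ or $(2N_n+1,1)$. So the regular points have measure $\prod_n(1-1/(2N_n))^{2n}>0$.

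Finally, given $A\in\mathcal A_n$ and $v\in V_n$, there is exactly one pair $(e,u')\in E_n\times V_n$ with $e+u'=A$ and $\bar e=v$. Since $g_{n,c}$ is a bijection, the regular triples $(c_n,e_n,u_n')$ correspond bijectively to the triples $(c_n,A_n,y_n)$.\qed

Define $\pi_\tst:S\to\mcd$ by giving block $n$ of $\pi_\tst(x)$ the active row $c_n$, the contents $A_n$ and the checksum \eqref{checksum}. Under the identification in Lemma \ref{model}, $\pi_\tst$ is the sum of the steps. So the cocycle \eqref{cocycle} becomes $\pi_\tst(x')-\pi_\tst(x)$.

\begin{lemma}\label{lift}
\begin{enumerate}
\item $\pi_\tst$ carries $\mu$ to $\nu$.
\item If $x\in S$, $d\in\mcd$ and $d-\pi_\tst(x)\in\Z$, then there is exactly one $x'$ tail equivalent to $x$ with $\pi_\tst(x')=d$.
\end{enumerate}
\end{lemma}

\pf Equation \eqref{checksum} can be solved downwards:
\begin{equation}\label{down}
y_n=g_{n,c_n}(\chi_n+y_{n+1}\rest n).
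\end{equation}
So, given the $c_n$ and $y_{N+1}$, the correspondence between $(y_1,\dots,y_N)$ and $(\chi_1,\dots,\chi_N)$ is a bijection. This proves the first item.

For the second, by \eqref{integer} there is an $N$ such that $d$ and $\pi_\tst(x)$ agree in all blocks $n\ge N$. Keep the coordinates $n\ge N$ of $x$. For $n<N$ read $(c_n,A_n,\chi_n)$ from $d$ and use \eqref{down}. This gives $x'$. Two solutions have the same $y_n$ for large $n$, and hence for all $n$ by \eqref{down}.\qed

\begin{definition}
The \emph{relay system} $\bk_\tst$ is the quotient of $S\times\Z$ obtained by identifying $(x,k)$ with $(x',k')$ when $x$ and $x'$ are tail equivalent and $\pi_\tst(x)+k=\pi_\tst(x')+k'$. The transformation is $T(x,k)=(x,k+1)$.
\end{definition}

By the uniqueness in Lemma \ref{lift}, each class meets each $S\times\{k\}$ at most once. So the identification has a Borel transversal, and $\bk_\tst$ is a standard $\sigma$-finite measure space. It is the space of ergodic components of the identification. Thus $\bk_\tst$ is the Mackey action of the cocycle \eqref{cocycle}.

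We identify $S$ with the image of $S\times\{0\}$ in $\bk_\tst$, and extend $\pi_\tst$ by $\pi_\tst(x,k)=\pi_\tst(x)+k$. We will use the following properties.
\begin{description}
\item[K1] The translates of $S$ cover $\bk_\tst$, and two points of $S$ lie in the same $T$-orbit if and only if they are tail equivalent. Hence $T$ is ergodic and all of its orbits are null.
\item[K2] $\pi_\tst\circ T=\pi_\tst+1$, and $\pi_\tst$ takes its values in $\mcd+\Z$.
\item[K3] $\pi_\tst^{-1}(\mcd)=S$.
\end{description}
The first two are immediate from the definition and the zero-one law. For K3, if $\pi_\tst(x)+k\in\mcd$, then Lemma \ref{lift} gives an $x'$ such that $(x,k)$ is identified with $(x',0)$.

Lemma \ref{splitting} now gives:

\begin{proposition}\label{weights}
The associated flow of $O(\lambda(\tst))$ is the suspension of $\bk_\tst$ under the roof $\log2$. In particular $M(\lambda(\tst))$ has type $\mathrm{III}_0$.
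\end{proposition}

\section{Displacement and Central Values}

Call $\beta\in\Z_2$ a \emph{central value} if $\nu\{d\in\mcd:d+\beta\in\mcd\}>0$.

\begin{lemma}\label{displacement}
Every central value is an integer.
\end{lemma}

\pf A central value $\beta$ is a difference of two points of $\mcd$. So it has an expansion with $|\beta_\iota|<B_\iota/2$. Let $\beta_n$ be block $n$ of this expansion. If $d$ and $d'=d+\beta$ both lie in $\mcd$, then by Lemma \ref{digits} we have $d'_\iota-d_\iota=\beta_\iota$ in every cell. Define the \emph{displacement} $\Delta_n(\beta)$ to be the proportion of $d_n\in\mcd_n$ for which the cellwise sum $d_n+\beta_n$ is not in $\mcd_n$. Then
\[
0<\nu\{d:d+\beta\in\mcd\}=\prod_n\big(1-\Delta_n(\beta)\big).
\]
It is enough to show that $\Delta_n(\beta)\ge1/8$ whenever $\beta_n\ne0$, for then only finitely many $\beta_n$ are non-zero.

Suppose that $\beta_{(n,c,j)}\ne0$, and choose $d_n\in\mcd_n$ uniformly. With probability $1/2$ row $c$ is inactive. Given this, the two entries of column $j$ are independent. The entry in row $c$ is uniform on $\{0,1\}$, so adding $\beta_{(n,c,j)}$ moves it out of $\{0,1\}$ with probability at least $1/2$. The entry in row $1-c$ is uniform on $2N_n-1\ge4$ values, so after adding $\beta_{(n,1-c,j)}$ it lies outside $\{0,1\}$ with probability at least $1/2$. Thus with probability at least $1/8$ neither entry in column $j$ of $d_n+\beta_n$ is in $\{0,1\}$. No element of $\mcd_n$ has such a column.\qed

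\begin{definition}
An isomorphism $\Phi:\bk_\tst\to\bk_{\tst'}$ is \emph{synchronous} if $\pi_{\tst'}\circ\Phi=\pi_\tst$.
\end{definition}

\begin{theorem}\label{central}
Every isomorphism $\Phi:\bk_\tst\to\bk_{\tst'}$ is the composition of a synchronous isomorphism with a power of $T$.
\end{theorem}

\pf By K2 the function $\pi_{\tst'}\circ\Phi-\pi_\tst$ is $T$-invariant. By K1 it is almost everywhere equal to a constant $\beta\in\Z_2$. Using K2 again, $\pi_\tst(x)+\beta\in\mcd+\Z$ for almost every $x\in S$. Since $\pi_\tst$ carries $\mu$ to $\nu$, there is an integer $k$ such that $\beta-k$ is a central value. By Lemma \ref{displacement}, $\beta$ is an integer. Then $T^{-\beta}\circ\Phi$ is synchronous.\qed

\section{Synchronous Isomorphisms}

\begin{theorem}\label{criterion}
Let $\tst=\la(\xi_n,s_n,\varepsilon_n)\ra$ and $\tst'=\la(\xi_n,s_n,\varepsilon_n')\ra$ be parallel test sequences. Then $\bk_\tst\cong\bk_{\tst'}$ if and only if there is an $a\in\F^\N$ such that for every $s$ the set
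\begin{equation}\label{fail}
\{n:s_n=s\text{ and }\xi_n\cdot a\ne\varepsilon_n+\varepsilon_n'\}
\end{equation}
is finite.
\end{theorem}

\pf We begin with a computation. Let $x=\la(c_n,A_n,y_n)\ra$ and $x'=\la(c'_n,A'_n,y'_n)\ra$ belong to $S$, and write $y_n'=y_n+(a_n,b_n)$ with $a_n,b_n\in\F^n$. By \eqref{g} and \eqref{checksum}, $\pi_{\tst'}(x')=\pi_\tst(x)$ if and only if for all $n$ we have $c_n'=c_n$, $A_n'=A_n$ and
\begin{align}
a_n&=a_{n+1}\rest n,\label{aeq}\\
b_n&=b_{n+1}\rest n+c_n\,(\xi_n\cdot a_n+\varepsilon_n+\varepsilon_n')\,\mathbf 1_{s_n}.\label{beq}
\end{align}
Equation \eqref{aeq} says that there is a single $a\in\F^\N$ with $a_n=a\rest n$ for all $n$. Given $a$, put
\[
\eta_n=\xi_n\cdot a+\varepsilon_n+\varepsilon_n' .
\]

\medskip\noindent{\bf Sufficiency.} Suppose that the sets \eqref{fail} are finite. For $x\in S$ and $s\le n$ define
\[
b_n(s)=\sum_{m\ge n,\ s_m=s}c_m\eta_m .
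\]
Only finitely many terms are non-zero, and \eqref{beq} holds. Let $\Phi(x)$ be obtained from $x$ by adding $(a\rest n,b_n)$ to $y_n$ for every $n$. The added vector depends only on $\la c_m:m\ge n\ra$. So $\Phi$ is a measure preserving involution of $S$ that preserves tail equivalence. By the computation above, $\pi_{\tst'}\circ\Phi=\pi_\tst$. Hence $(x,k)\mapsto(\Phi(x),k)$ induces an isomorphism from $\bk_\tst$ to $\bk_{\tst'}$.

\medskip\noindent{\bf Necessity.} Suppose that $\bk_\tst\cong\bk_{\tst'}$. By Theorem \ref{central} there is a synchronous isomorphism $\Phi$. Work on a $T$-invariant conull set on which $\Phi T=T\Phi$ and $\pi_{\tst'}\circ\Phi=\pi_\tst$ hold everywhere. By K3, $\Phi$ maps $S$ to $S$. By K1, it takes tail equivalent points to tail equivalent points.

Applying the computation to $x'=\Phi(x)$ gives measurable functions $a(x)$ and $b_n(x)$ satisfying \eqref{aeq} and \eqref{beq}. If $x$ and $\tilde x$ are tail equivalent then so are their images, and therefore
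\begin{equation}\label{eventually}
a(x)\rest m=a(\tilde x)\rest m\quad\text{and}\quad b_m(x)=b_m(\tilde x)\qquad\text{for all large }m.
\end{equation}
Thus $a(x)$ is tail invariant, and so it is almost everywhere equal to a constant $a$. In particular the $\eta_n$ are constants.

Fix $s$, and let $F(x)$ be the $s^{th}$ coordinate of $b_s(x)$. Let $\rho_n:S\to S$ change $c_n$ to $1-c_n$ and leave everything else fixed. It preserves $\mu$. Suppose that $s_n=s$, so that $n\ge s$, and put $\tilde x=\rho_n(x)$. Start from \eqref{eventually} and apply \eqref{beq} downwards. We find that $b_m(\tilde x)=b_m(x)$ for all $m>n$, and that
\[
b_m(\tilde x)=b_m(x)+\eta_n\mathbf 1_s\qquad\text{for }s\le m\le n.
\]
Taking $m=s$ gives
\begin{equation}\label{flip}
F\circ\rho_n=F+\eta_n\quad\text{almost everywhere.}
\end{equation}
Choose a function $F^*$ of finitely many coordinates with $\mu(F\ne F^*)<1/2$. For large $n$ we have $F^*\circ\rho_n=F^*$, so $F\circ\rho_n=F$ on a set of positive measure. By \eqref{flip}, $\eta_n=0$ for all large $n$ with $s_n=s$. This says that the set \eqref{fail} is finite.\qed

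\section{Smooth Realization}\label{smooth}

This section is needed only for the statements about diffeomorphisms.

\begin{proposition}\label{realization}
There are an irrational $\alpha$ and a continuous map $\tst\mapsto f_\tst\in\diff$ such that each $f_\tst$ has rotation number $\alpha$, is ergodic for Lebesgue measure, and has as its associated flow the suspension of $\bk_\tst$ under the roof $\log 2$.
\end{proposition}

\subsection{Approximation by Conjugacy}

Write $R_\beta$ for rotation by $\beta$, and fix a complete metric $\mathrm{dist}$ for the $C^\infty$ topology on $\diff$. Let $\lambda_n=\lambda_n(\tst)$ have length $r_n$. We will choose rationals $\delta_n>0$ and integers $L_n$ that do not depend on $\tst$. Put $q_1=1$, $p_1=0$ and
\[
q_{n+1}=L_nq_n,\qquad p_{n+1}=L_np_n+1,\qquad\alpha_n=p_n/q_n .
\]
Thus $\alpha_{n+1}=\alpha_n+1/q_{n+1}$. A \emph{level $n$ interval} is one of the form $[j/q_n,(j+1)/q_n)$.

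\begin{numreq}\label{nr1}
$4r_n\delta_n<4^{-n}$.
\end{numreq}

Take the piecewise affine homeomorphism of $[0,1]$ that has slope $r_n\lambda_n(i)$ on $[(i-1)/r_n,i/r_n]$. Alter it within distance $\delta_n$ of the points $i/r_n$ to get a $C^\infty$ diffeomorphism $\varphi_n$ that is the identity near $0$ and $1$. Make one such choice for each possible $\lambda_n$. Then $\varphi_n$ is affine with slope $r_n\lambda_n(i)$ on
\[
I_{n,i}=\Big[\frac{i-1}{r_n}+\delta_n,\ \frac i{r_n}-\delta_n\Big],\qquad 1\le i\le r_n.
\]
Let $h_n$ act on each level $n$ interval as a rescaled copy of $\varphi_n$. It commutes with $R_{\alpha_n}$. Put
\[
H_n=h_1\circ\dots\circ h_n,\qquad f_n=H_nR_{\alpha_{n+1}}H_n^{-1},\qquad f_0=\mathrm{id}.
\]
Note that $f_{n-1}=H_nR_{\alpha_n}H_n^{-1}$.

\begin{numreq}\label{nr2}
$L_n$ is a multiple of $q_n$ and of $r_n$, the number $\delta_nL_n$ is an integer at least $3q_n$, and $2r_nq_n/L_n<4^{-n}$.
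\end{numreq}

\begin{numreq}\label{nr3}
$\|H_n'\|_\infty/L_n<2^{-n}$ and $\mathrm{dist}(f_n,f_{n-1})<2^{-n}$.
\end{numreq}

These requirements are consistent. At stage $n$ there are finitely many possibilities for $(\lambda_1,\dots,\lambda_n)$. First choose $\delta_n$ small enough for all of them. This leaves finitely many possibilities for $H_n$, none of which depends on $L_n$. As $L_n\to\infty$ we have $f_n\to f_{n-1}$. So a single large and sufficiently divisible $L_n$ works for every $\tst$.

Since $q_n$ divides $L_n$, the numbers $p_{n+1}$ and $q_{n+1}$ are relatively prime. The limit $\alpha=\lim\alpha_n$ satisfies $0<\alpha-\alpha_n<2/q_{n+1}$, and $L_n\to\infty$, so $\alpha$ is irrational. Let $f_\tst=\lim f_n$. It depends continuously on $\tst$, because $f_n$ depends only on the first $n$ tests and $\mathrm{dist}(f_\tst,f_n)\le2^{-n}$.

For $k>n$ the map $h_k$ preserves each level $n+1$ interval $I$, so $H_k(I)=H_n(I)$. This image has positive length less than $2^{-n}$. Hence the $H_n$ converge uniformly to a homeomorphism $H$, and $f_\tst H=HR_\alpha$. So $f_\tst$ has rotation number $\alpha$. A $C^2$ circle diffeomorphism with irrational rotation number is ergodic for Lebesgue measure, by a theorem of Herman and Katok \cite[Chapter VII]{Herman}.

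Let $m(I)=|H(I)|$. Then $f_\tst$ with Lebesgue measure is isomorphic to $R_\alpha$ with the measure $m$. For a level $n+1$ interval, $m(I)=|H_n(I)|$.

\subsection{The Dynamical Coordinates}

For $\theta\in[0,1)$ put $j_n(\theta)=\lfloor q_n\theta\rfloor$, and define digits $0\le\theta_n<L_n$ by $j_{n+1}(\theta)=L_nj_n(\theta)+\theta_n$. As in \cite{FW}, let $D_n(\theta)$ be the position of $\theta$ in the dynamical ordering of the level $n$ intervals:
\[
0\le D_n(\theta)<q_n,\qquad p_nD_n(\theta)\equiv j_n(\theta)\pmod{q_n}.
\]
Let $\gamma_n(\theta)\in\{0,\dots,L_n-1\}$ be the residue of $\theta_n-D_n(\theta)$ modulo $L_n$. Since $D_n$ is a function of $\theta_1,\dots,\theta_{n-1}$, the tuples $(\gamma_1,\dots,\gamma_n)$ are in bijection with the level $n+1$ intervals.

Let $C_{n,i}$ be the set of integers $\gamma$ with $[\gamma/L_n,(\gamma+q_n)/L_n]\subseteq I_{n,i}$. For every $i$ it has size
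\[
K_n=L_n/r_n-2\delta_nL_n-q_n+1,
\]
and $r_nK_n/L_n>1-4^{-n}$ by Requirements \ref{nr1} and \ref{nr2}. Put $C_n=\bigcup_iC_{n,i}$ and
\[
G=\{\theta:\gamma_n(\theta)\in C_n\text{ for all }n\}.
\]
If $\gamma_n(\theta)\in C_{n,i}$, then
\begin{equation}\label{nowrap}
\theta_n=\gamma_n(\theta)+D_n(\theta)\quad\text{and}\quad[\theta_n/L_n,(\theta_n+1)/L_n]\subseteq I_{n,i}.
\end{equation}

\begin{lemma}\label{product}
We have $m(G)>0$. The map $\theta\mapsto\la\gamma_n(\theta)\ra$ identifies $G$, with normalized measure, with the product space $\prod_nC_n$ in which each point of $C_{n,i}$ has mass $\lambda_n(i)/K_n$.
\end{lemma}

\pf Let $I$ be a level $n+1$ interval with $\gamma_k\in C_{k,i_k}$ for all $k\le n$. By \eqref{nowrap}, $h_n$ maps $I$ affinely, with slope $r_n\lambda_n(i_n)$, into the level $n$ interval containing $I$. By induction $H_n$ is affine on $I$, and
\[
m(I)=\prod_{k\le n}\frac{r_k\lambda_k(i_k)}{L_k}.
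\]
Summing over the admissible values of the later coordinates gives
\[
m(I\cap G)=m(I)\prod_{k>n}\frac{r_kK_k}{L_k},\qquad m(G)=\prod_{k\ge1}\frac{r_kK_k}{L_k}>0.
\]
The ratio of these is $\prod_{k\le n}\lambda_k(i_k)/K_k$.\qed

\begin{lemma}\label{orbits}
There is a set $G_0$ of full measure in $G$ such that for $\theta,\theta'\in G_0$, we have $\theta'\in\theta+\Z\alpha$ modulo $1$ if and only if $\gamma_n(\theta)=\gamma_n(\theta')$ for all large $n$.
\end{lemma}

\pf The condition
\begin{equation}\label{interior}
q_n\le D_{n+1}(\theta)<q_{n+1}-q_n
\end{equation}
fails on $2q_n$ intervals of level $n+1$. Their total measure is at most $2\|H_n'\|_\infty/L_n<2^{1-n}$. By the Borel--Cantelli lemma, the set $G_0$ of points of $G$ satisfying \eqref{interior} for all large $n$ has full measure in $G$.

Suppose that $\theta'=\theta+k\alpha$ modulo $1$. By \eqref{nowrap} the fractional part of $q_n\theta$ lies in $[\delta_n,1-\delta_n]$. For large $n$ we have $|kq_n(\alpha-\alpha_n)|\le2|k|/L_n<\delta_n$. Therefore
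\begin{equation}\label{congruence}
j_n(\theta')\equiv j_n(\theta)+kp_n\pmod{q_n}
\end{equation}
for all large $n$. This gives $D_n(\theta')\equiv D_n(\theta)+k\pmod{q_n}$, and by \eqref{interior} the two sides are equal for large $n$. Reducing the congruence \eqref{congruence} for $n+1$ modulo $L_n$ gives $\theta_n'\equiv\theta_n+k$. Hence $\gamma_n(\theta')=\gamma_n(\theta)$ for large $n$.

Conversely, suppose that $\gamma_n(\theta')=\gamma_n(\theta)$ and \eqref{interior} hold for all $n\ge N$. Let $k=D_N(\theta')-D_N(\theta)$, so $|k|<q_N$. We show by induction that $D_n(\theta')-D_n(\theta)=k$ for all $n\ge N$. If this holds for $n$, then \eqref{congruence} holds for $n$, and $\theta_n'-\theta_n=k$ by \eqref{nowrap}. So
\[
j_{n+1}(\theta')-j_{n+1}(\theta)\equiv kp_nL_n+k=kp_{n+1}\pmod{q_{n+1}}.
\]
Thus $D_{n+1}(\theta')\equiv D_{n+1}(\theta)+k\pmod{q_{n+1}}$, and \eqref{interior} turns this into an equality. Consequently \eqref{congruence} holds for all $n\ge N$. Dividing by $q_n$ and letting $n\to\infty$ gives $\theta'=\theta+k\alpha$ modulo $1$.\qed

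We can now finish the proof of Proposition \ref{realization}. By Lemmas \ref{product} and \ref{orbits}, the orbit relation of $f_\tst$ restricted to a set of positive measure is the tail relation of a product measure. Its $n^{th}$ factor is obtained by splitting each point of $\lambda_n(\tst)$ into $K_n$ equal parts. Since $f_\tst$ is ergodic, this restriction has the same associated flow as $f_\tst$. By Lemma \ref{splitting}, that flow is the suspension of $\bk_\tst$.\qed

\section{The Proof of the Main Theorem}\label{proof}

Let $s_n-1$ be the exponent of $2$ in $n$. Then $1\le s_n\le n$, and every positive integer occurs infinitely often as a value of $s_n$. Given a tree $\mct$, define $\xi_n\in\F^n$ as follows.
\begin{itemize}
\item If $s_n=1$, then $\xi_n\cdot a=a(1)$.
\item If $s_n=i+1$ with $i\ge1$, then
\[
\xi_n\cdot a=a(i)+\sum\big\{a(j):j\le n,\ \sigma_j\in\mct,\ \sigma_j\text{ is an immediate successor of }\sigma_i\big\}.
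\]
\end{itemize}
Let $\tst^0$ and $\tst^1$ be the parallel test sequences with these $\xi_n$ and $s_n$, where $\varepsilon_n^0=0$ for all $n$, and $\varepsilon^1_n=1$ exactly when $s_n=1$. The first $n$ tests depend only on $\mct\cap\{\sigma_1,\dots,\sigma_n\}$. So $\tst^0$ and $\tst^1$ are continuous functions of $\mct$.

\begin{lemma}\label{tree}
$\bk_{\tst^0}\cong\bk_{\tst^1}$ if and only if $\mct$ has an infinite branch.
\end{lemma}

\pf We apply Theorem \ref{criterion}. Suppose that $\mct$ has an infinite branch. Put $a(i)=1$ if $\sigma_i$ is an initial segment of the branch, and $a(i)=0$ otherwise. Then $a(1)=1$, so the set \eqref{fail} is empty for $s=1$. A node on the branch has exactly one immediate successor on the branch, and that successor belongs to $\mct$. A node off the branch has none. So for each $i$ we have $\xi_n\cdot a=0$ for all large $n$ with $s_n=i+1$. Hence all of the sets \eqref{fail} are finite.

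Conversely, suppose that these sets are finite for some $a$. The case $s=1$ gives $a(1)=1$. If $a(i)=1$, choose an $n$ with $s_n=i+1$ and $\xi_n\cdot a=0$. Then $\sigma_i$ has an immediate successor $\sigma_j\in\mct$ with $a(j)=1$. Starting at $\sigma_1=\emptyset$ and repeating this step produces an infinite branch.\qed

\noindent{\bf Proof of Theorem \ref{precise}.} For $i=0,1$ put $\lambda^i=\lambda(\tst^i)$ and $f^i=f_{\tst^i}$. These depend continuously on $\mct$. By Propositions \ref{weights} and \ref{realization}, both $O(\lambda^i)$ and $f^i$ have the suspension of $\bk_{\tst^i}$ as their associated flow. By K1 they have type $\mathrm{III}_0$. By Theorem \ref{krieger}, each of items 2, 3 and 4 is equivalent to the conjugacy of the two suspensions. By Lemma \ref{suspension} this is equivalent to $\bk_{\tst^0}\cong\bk_{\tst^1}$, and by Lemma \ref{tree} it is equivalent to item 1.\qed

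\noindent{\bf Proof of Corollary \ref{cor} and Theorem \ref{main}.} The three relations are analytic by Section \ref{dst}. Theorem \ref{precise} reduces the set of trees with an infinite branch to each of them by a continuous map. So they are complete analytic, and not Borel. Complete invariants of the kind described in the corollary would exhibit the relation as the preimage of a Borel set under a Borel map, which is impossible.\qed

\begin{thebibliography}{99}

\bibitem{AK} D.~V. Anosov and A.~B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trudy Moskov. Mat. Ob\v s\v c.} 23 (1970), 3--36.

\bibitem{AW} H. Araki and E.~J. Woods, A classification of factors, \emph{Publ. Res. Inst. Math. Sci. Ser. A} 4 (1968), 51--130.

\bibitem{CW1} A. Connes and E.~J. Woods, Approximately transitive flows and ITPFI factors, \emph{Ergodic Theory Dynam. Systems} 5 (1985), 203--236.

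\bibitem{CW2} A. Connes and E.~J. Woods, Hyperfinite von Neumann algebras and Poisson boundaries of time dependent random walks, \emph{Pacific J. Math.} 137 (1989), 225--243.

\bibitem{DGKKK} K. Deka, F. Garc\'ia-Ramos, K. Kasprzak, P. Kunde and D. Kwietniak, The conjugacy and flip conjugacy problem for Cantor minimal systems, arXiv:2609.14656.

\bibitem{DK} T. Downarowicz and J. Kwiatkowski, Weak closure theorem fails for $\Z^2$-actions, \emph{Studia Math.} 153 (2002), 115--125.

\bibitem{Effros} E.~G. Effros, The Borel space of von Neumann algebras on a separable Hilbert space, \emph{Pacific J. Math.} 15 (1965), 1153--1164.

\bibitem{FRW} M. Foreman, D.~J. Rudolph and B. Weiss, The conjugacy problem in ergodic theory, \emph{Ann. of Math.} 173 (2011), 1529--1586.

\bibitem{FW} M. Foreman and B. Weiss, Measure preserving diffeomorphisms of the torus are unclassifiable, \emph{J. Eur. Math. Soc.} 24 (2022), 2605--2690; arXiv:1705.04414.

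\bibitem{GK} M. Gerber and P. Kunde, Anti-classification results for the Kakutani equivalence relation, arXiv:2109.06086.

\bibitem{Herman} M.~R. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. IH\'ES} 49 (1979), 5--233.

\bibitem{Katz} Y. Katznelson, The action of diffeomorphism of the circle on the Lebesgue measure, \emph{J. Analyse Math.} 36 (1979), 156--166.

\bibitem{Kechris} A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Krieger} W. Krieger, On ergodic flows and the isomorphism of factors, \emph{Math. Ann.} 223 (1976), 19--70.

\bibitem{Kunde} P. Kunde, Anti-classification results for weakly mixing diffeomorphisms, arXiv:2303.12900.

\bibitem{vN} J. von Neumann, On infinite direct products, \emph{Compositio Math.} 6 (1939), 1--77.

\bibitem{Powers} R.~T. Powers, Representations of uniformly hyperfinite algebras and their associated von Neumann rings, \emph{Ann. of Math.} 86 (1967), 138--171.

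\bibitem{ST} R. Sasyk and A. T\"ornquist, Turbulence and Araki--Woods factors, \emph{J. Funct. Anal.} 259 (2010), 2238--2252.

\bibitem{Schmidt} K. Schmidt, \emph{Cocycles on Ergodic Transformation Groups}, Macmillan Company of India, 1977.

\bibitem{Solecki} S. Solecki, Equivalence relations induced by actions of Polish groups, \emph{Trans. Amer. Math. Soc.} 347 (1995), 4765--4777.

\bibitem{Woods} E.~J. Woods, The classification of factors is not smooth, \emph{Canad. J. Math.} 25 (1973), 96--102.

\end{thebibliography}

\end{document}
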